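\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\BB{{\mathbb B}}
\def\cN{{\mathcal N}}
\def\cF{{\mathcal F}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}
\begin{document}

\title[Quasi-periodic forces without almost periodic solutions]
{Navier--Stokes equations with quasi-periodic forces and no almost periodic solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we answer in the negative the question whether the Navier--Stokes equations with an almost periodic force of arbitrary size must have an almost periodic solution. In every smooth bounded domain of dimension two or three, for every viscosity and every Diophantine frequency ratio, we construct a smooth quasi-periodic force with two frequencies for which no Leray--Hopf solution is almost periodic, even weakly or asymptotically. The force can be supported in any given open set. For a generic phase there is exactly one bounded solution, and Shcherbakov's comparability method shows that it is almost automorphic. Two frequencies is the least possible number.
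\end{abstract}
\maketitle

\section{Introduction}

The question whether a viscous fluid inherits the recurrence of the force that drives it goes back to Serrin \cite{Se}. For periodic forces it was answered soon afterwards by Yudovich \cite{Yu}, Prodi \cite{Pd} and Prouse \cite{P1}: in a bounded domain, a periodic force of any size has a weak solution with the same period.

Almost periodic forces were taken up at the same time. Foias \cite{Fo} in dimension three and Prouse \cite{P2} in dimension two obtained almost periodic solutions under a smallness assumption; see also Amerio and Prouse \cite{AP} and Levitan and Zhikov \cite{LZ}. Later work on small solutions includes Farwig and Taniuchi \cite{FT} for unbounded domains and Montalto \cite{Mo} for smooth quasi-periodic forces. For forces of arbitrary size, Bongolan-Walsh, Cheban and Duan \cite{BCD} obtained a Birkhoff recurrent solution in dimension two. Opial \cite{Op} and Fink and Frederickson \cite{FF} showed that boundedness, or even dissipativity, does not give an almost periodic solution for ordinary differential equations. In those examples the whole time dependent vector field is at one's disposal. For a fluid the nonlinearity is fixed, and only an additive force can be chosen.

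We consider
\begin{equation}\label{NS}
\partial_tu-\nu\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \dv u=0,\qquad u|_{\partial\Omega}=0,
\end{equation}
in a bounded connected domain $\Omega\subset\R^d$, $d=2,3$, with smooth boundary. \emph{Does every almost periodic force have an almost periodic solution?} To our knowledge this has been open since \cite{Fo,P2}, even for $d=2$. We prove that the answer is no in every domain. It remains no for $C^\infty$ quasi-periodic forces with two frequencies of any prescribed Diophantine ratio, supported in any prescribed open subset of $\Omega$. For these forces no Leray--Hopf solution is even asymptotically almost periodic. No regularity is assumed of the solutions when $d=3$.

Our starting point is the method of Liu and Liu \cite{LL}, which follows Cheban and Liu \cite{CL} and Shcherbakov \cite{Sh}. One proves that the bounded solution is unique, and deduces that its translates converge whenever those of the coefficients do. In \cite{LL} uniqueness holds on the whole hull, and the solution inherits every type of recurrence. We tune the force so that uniqueness holds asymptotically along one sequence of translates. Along that sequence all bounded solutions converge to one particular solution, whose past and future have different mean values. Hence no solution can be almost periodic. The same argument gives uniqueness, and with it an almost automorphic solution, on a residual part of the hull.

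Two constructions are needed. The first shows that a force independent of the state can imitate linear feedback of finite rank. It combines the generation of Lie brackets by fast oscillations (Kurzweil and Jarn\'ik \cite{KJ}; see Agrachev and Sarychev \cite{AS} for fluids), the anisotropic kinetic alpha effect of Frisch, She and Sulem \cite{FSS}, and the nonlocality of the pressure. The second concerns quasi-periodically forced interval maps. The critical orbit built there is a sink-source orbit, and the induction on scales is modelled on Young \cite{Yo}, Bjerkl\"ov \cite{Bj}, J\"ager \cite{Ja} and Fuhrmann \cite{Fu}. We must exclude all almost periodic orbits at once, so we use decreasing maps and give a full proof.

Section 2 collects definitions and classical facts. Section 3 treats linear feedback (Theorem \ref{feedback}) and Section 4 the scalar equations (Theorem \ref{scalar}). Section 5 contains the main result, Theorem \ref{main}. Section 6 gives two applications.

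\section{Preliminaries}

\subsection{Almost periodic and almost automorphic functions}
For a complete metric space $\mathcal Y$, give $C(\R,\mathcal Y)$ the topology of locally uniform convergence, and write $\varphi^h=\varphi(\cdot+h)$.

\begin{definition}
A continuous function on $\R$, or a sequence on $\Z$, is \emph{almost periodic} if its translates are relatively compact for uniform convergence. A real function on a half-line $[t_0,\infty)$ is \emph{asymptotically almost periodic} if it differs from an almost periodic function by $o(1)$. A function $\varphi$ is \emph{almost automorphic} if every real sequence has a subsequence $(t_n)$ with $\varphi^{t_n}\to\psi$ and $\psi^{-t_n}\to\varphi$ in $C(\R,\mathcal Y)$ for some $\psi$.
\end{definition}

A pointwise limit of translates of an almost periodic sequence is almost periodic. A real almost periodic sequence has the same mean over the positive and the negative integers, and it vanishes identically if it tends to $0$ at $+\infty$.

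Let $\T=\R/\Z$, and let $\langle\theta\rangle$ be the distance from $\theta$ to $0$ in $\T$. A number $\alpha$ is \emph{Diophantine} if for some $\gamma,\kappa>0$
\begin{equation}\label{dio}
\langle k\alpha\rangle\ge\gamma|k|^{-\kappa}\qquad(k\in\Z\setminus\{0\}).
\end{equation}

\subsection{Shcherbakov's comparability method}
Let $\mathfrak N_\varphi$ be the set of sequences $(t_n)$ with $\varphi^{t_n}\to\varphi$, and $\mathfrak M_\varphi$ the set of those for which $\varphi^{t_n}$ converges. One calls $u$ \emph{comparable} with $f$ if $\mathfrak N_f\subseteq\mathfrak N_u$, and \emph{strongly comparable} if $\mathfrak M_f\subseteq\mathfrak M_u$. A function strongly comparable with an almost periodic function is almost periodic \cite{Sh,CL,LL}.

\subsection{Solutions of the Navier--Stokes equations}
Replacing $u(t,x)$ by $\nu^{-1}u(t/\nu,x)$, we assume $\nu=1$. Let $H$ and $V$ be the closures of the divergence free test fields in $L^2$ and $H^1_0$, with norms $|u|$ and $\|u\|=|\nabla u|$. Let $P$ be the Leray projector, $A=-P\Delta$ and $B(u,v)=P(u\cdot\nabla v)$. Denote by $\lambda_1$ the first eigenvalue of $A$, by $\Pi$ its eigenprojection, and by $\BB_r$ the closed ball of radius $r$ in $V$. We have
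\begin{equation}\label{L4}
\|B(u,v)\|_{V'}\le\|u\|_{L^4}\|v\|_{L^4},\qquad \|v\|_{L^4}\le C|v|^{1/4}\|v\|^{3/4}.
\end{equation}

\begin{definition}
A \emph{Leray--Hopf solution} on an interval is a weakly continuous $u\in L^\infty_{loc}(H)\cap L^2_{loc}(V)$ which solves $u'+Au+B(u,u)=Pf$ and satisfies
\[
|u(t)|^2+2\int_s^t\|u\|^2\le|u(s)|^2+2\int_s^t(f,u)\qquad\text{for all }t\ge s
\]
for almost every $s$. Such times $s$ are called \emph{admissible}. A solution is \emph{strong} if it lies in $\mathcal W=H^1(H)\cap L^2(D(A))\subset C(V)$ on compact intervals. \emph{Bounded} means bounded in $H$.
\end{definition}

The following facts are classical; see \cite{CF,FMRT,So}. The analytic dependence is the implicit function theorem in $\mathcal W$.

\begin{prop}\label{classical}
\begin{enumerate}
\item The data $(u_0,f)\in V\times L^2(0,T;L^2)$ having a strong solution on $[0,T]$ form an open set, on which the solution is an analytic function with values in $\mathcal W$. A solution in $C([0,T];V)$ is strong.
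\item Let $s$ be admissible for a Leray--Hopf solution $u$. Then
\begin{equation}\label{absorb}
|u(t)|^2\le e^{-\lambda_1(t-s)}|u(s)|^2+\lambda_1^{-2}\sup|f|^2\qquad(t\ge s).
\end{equation}
If $u(s)\in V$, then $u$ equals the strong solution starting from $u(s)$ as long as the latter exists.
\item For some $r_0>0$ the unforced strong solution $S(t)u$ is global for $u\in\BB_{r_0}$. Its time derivatives are bounded in $D(A)$ on compact subsets of $(0,\infty)$, uniformly in $u$. If $u_n\rightharpoonup u$ in $\BB_{r_0}$, then $S(\cdot)u_n\to S(\cdot)u$ in $C^1_{loc}((0,\infty);V)$.
\end{enumerate}
\end{prop}

The next limit is due to Foias and Saut \cite{FS}.

\begin{lemma}\label{decay}
If $r_0$ is small, the maps $e^{\lambda_1t}S(t)$ are holomorphic and uniformly bounded on the ball of radius $2r_0$ in the complexification of $V$. As $t\to\infty$ they converge uniformly there to a map $W$ with $DW(0)=\Pi$.
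\end{lemma}

\begin{proof}
For $0\le t\le1$, $S(t)$ is holomorphic near $0$ and $S(t)u=e^{-tA}u+O(\|u\|^2)$. So $a_n=e^{\lambda_1n}S(n)u$ satisfies $a_{n+1}=e^{\lambda_1-A}a_n+O(e^{-\lambda_1n}\|a_n\|^2)$. The operator $e^{\lambda_1-A}$ has norm $1$ and its powers tend to $\Pi$ in norm. Hence, for small $u$, $\|a_n\|\le2\|u\|$ and $a_n$ converges uniformly to $W(u)=\Pi u+O(\|u\|^2)$ in the range of $\Pi$. The first formula covers noninteger times.
\end{proof}

\section{Linear feedback}

Fix $T>0$, $r\in[0,r_0]$ and a ball $O$ with closure in $\Omega$. Let $\mathcal D$ be the space of divergence free fields in $C_c^\infty(O)$, and put $\mathcal Z=\Delta\mathcal D\subset\mathcal D$. Let $\mathcal U$ be the space of finite sums $\sum\varphi_j(t)U_j(x)$ with $\varphi_j\in C_c^\infty(0,T)$ and $U_j\in\mathcal D$. We study
\begin{equation}\label{pert}
v'+Av+B(v,v)=\cN(t)v,\qquad v\in C([0,T];V).
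\end{equation}
For $U\in\mathcal U$ put
\[
L_Uv=-B(U,v)-B(v,U),\qquad f_U=\partial_tU-\Delta U+U\cdot\nabla U .
\]
Then $f_U\in C_c^\infty((0,T)\times O)$. The field $u=U+v$ solves \eqref{NS} with force $f_U$ exactly when $v$ solves \eqref{pert} with $\cN=L_U$, and $u=v$ at times $0$ and $T$.

For $\sigma\ge1$ let $\Lambda=A+\sigma$, and let $V^1,V^0,V^{-1}$ be $V,H,V'$ with the norms $|\Lambda^{s/2}\cdot|$, $s=1,0,-1$. The norm $\|N\|_\sigma$ of $N:V^1\to V^{-1}$ is nonincreasing in $\sigma$. We say that $N$ is of \emph{lower order} if $\|N\|_\sigma\to0$ as $\sigma\to\infty$. This holds if $N:H\to V'$ is bounded. Fourier transforms are normalized by $v(t)=\int e^{i\tau t}\hat v(\tau)\,d\tau$.

A \emph{perturbation} is a finite sum $\cN=\sum\varphi_j(t)N_j$ with $\varphi_j\in C_c^\infty(0,T)$ and $N_j\in L(V,V')$. It is of lower order if all $N_j$ are, and \emph{tame} if $\sum\|\hat\varphi_j\|_{L^1}\|N_j\|_\sigma\le1/4$ for large $\sigma$. For tame $\cN$, the energy estimate and \eqref{L4} give uniqueness for \eqref{pert}. The same estimate for difference quotients in time, started in the initial interval where $\cN=0$, gives $v\in H^1(t_0,T;V)$ for all $t_0>0$.

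Let $\Phi_\cN$ be the map $v(0)\mapsto v(T)$, and $M_\cN\in L(V)$ the corresponding map with $B$ omitted. Let $\mathcal P$ be the set of tame $\cN$ for which $\Phi_\cN$ is defined on $\BB_r$, and put
\[
\dist(\cN,\cN')=\sup_{\BB_r}\|\Phi_\cN-\Phi_{\cN'}\|+\|M_\cN-M_{\cN'}\|_{L(V)}.
\]

\begin{theorem}\label{feedback}
Suppose that the radius of $O$ is small, depending only on $\Omega$ and the centre. Let $K$ be a linear combination of operators $v\mapsto(v,z)z'$ with $z,z'\in\mathcal Z$, and let $\varphi\in C_c^\infty(0,T)$ be such that $\varphi K\in\mathcal P$. Then for each $\eps>0$ there is $U\in\mathcal U$ with $L_U\in\mathcal P$ and $\dist(L_U,\varphi K)<\eps$.
\end{theorem}

We use the spaces $\cF^s$ and $X^\pm$ on the whole time axis, with norms
\[
\|v\|_{\cF^s}=\int|\Lambda^{s/2}\hat v(\tau)|\,d\tau,\qquad
\|v\|_{X^\pm}=\int\big|(|\tau|+\Lambda)^{\pm1/2}\hat v(\tau)\big|\,d\tau .
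\]
The inclusions $X^+\subset\cF^1\subset C_b(\R;V)$ and $\cF^{-1}\subset X^-$ have norm at most $1$, and $H^1(\R;V^s)\subset\cF^s$. The operator $D=\partial_t+\Lambda:X^+\to X^-$ is an isomorphism, with $\|D^{-1}\|\le\sqrt2$.

\begin{lemma}\label{conv}
Let $\cN_n,\cN$ be tame and vanish outside one compact subset of $(0,T)$. Suppose that for each large $\sigma$:
\begin{enumerate}
\item[(C1)] $\|\cN_n\|_{X^+\to X^-}\le1/4$ for all large $n$;
\item[(C2)] for each Schwartz function $v:\R\to V$ there are $v_n\in X^+$ with $v_n\to v$ in $\cF^1$ and $(D-\cN_n)v_n\to(D-\cN)v$ in $X^-$.
\end{enumerate}
If $\cN\in\mathcal P$, then $\cN_n\in\mathcal P$ for large $n$ and $\dist(\cN_n,\cN)\to0$.
\end{lemma}

\begin{proof}
{\bf Step 1. The inverses converge.} Let $\mathcal R:\cF^1\to\cF^{-1}$ have norm at most $1/4$. By the Neumann series, $\mathcal G_n=(D-\cN_n-\mathcal R)^{-1}$ and $\mathcal G=(D-\cN-\mathcal R)^{-1}$ map $X^-$ to $X^+$ with norm at most $5$. By (C2), $\mathcal G_np\to\mathcal Gp$ in $\cF^1$ whenever $\mathcal Gp$ is a Schwartz function. By density this holds for all $p\in X^-$.

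{\bf Step 2. The solutions converge.} Let $a_n\rightharpoonup a$ in $\BB_r$. We show that $\Phi_{\cN_n}(a_n)$ exists for large $n$ and tends to $\Phi_\cN(a)$. The argument also applies to subsequences and to the constant sequence $\cN$, so uniform convergence follows from weak compactness.

Let all the perturbations vanish on $[0,2t_0]$. Let $v$ solve \eqref{pert} with $v(0)=a$, and continue it a little beyond $T$ without force. Take a smooth $\zeta$ which vanishes for $t\le t_0$, equals $1$ on $[2t_0,T]$, and is supported where $v$ is defined. Then $w=\zeta v\in H^1(\R;V)$ solves
\[
w'+Aw+B(w,w)=\cN w+p,\qquad p=\zeta'v+(\zeta^2-\zeta)B(v,v).
\]
Define $p_n$ by the same formula with $S(t)a_n$ in place of $v$ on $[t_0,2t_0]$, and by $p_n=p$ elsewhere. Then $p_n\to p$ in $H^1(\R;V')$ by Proposition \ref{classical}(3).

Put $\mathcal Ry=-B(w,y)-B(y,w)$. By \eqref{L4} its norm is $O(\sigma^{-1/8})$. Fix $\sigma$ so large that Step 1 applies. The equation shows that $\tilde w=e^{-\sigma t}w\in X^+$, and
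\[
\mathcal G_n(\cN_n-\cN)\tilde w=\mathcal G_n\mathcal G^{-1}\tilde w-\tilde w\to0\quad\text{in }\cF^1 .
\]
Let $\zeta_1\in C_c^\infty(\R)$ equal $1$ on $[0,T]$. Since $B:\cF^1\times\cF^1\to\cF^{-1}$ is bounded, the contraction principle gives real solutions $y_n\to0$ in $\cF^1$ of
\[
y=\mathcal G_n\big[(\cN_n-\cN)\tilde w+e^{-\sigma t}(p_n-p)-\zeta_1e^{\sigma t}B(y,y)\big].
\]
On $(-\infty,t_0]$, $y_n$ is bounded and $\frac{d}{dt}|y_n|^2\le-2\sigma|y_n|^2$, so $y_n=0$ there. On $[0,T]$, $w_n=w+e^{\sigma t}y_n$ solves $w_n'+Aw_n+B(w_n,w_n)=\cN_nw_n+p_n$. By uniqueness $w_n=\zeta S(t)a_n$ on $[0,2t_0]$. Therefore $\Phi_{\cN_n}(a_n)=w_n(T)\to w(T)$.

Omitting $B$ and taking $a_n$ in the unit ball proves that $M_{\cN_n}\to M_\cN$.
\end{proof}

Let $\mathbb S$ be the space of symmetric $d\times d$ matrices. For $\mathsf C\in C_c^\infty(O;L(\R^d,\mathbb S))$ put $N_{\mathsf C}v=P\dv(\mathsf Cv)$. Then
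\begin{equation}\label{NC}
\|N_{\mathsf C}\|_{H\to V^{-1}}+\|N_{\mathsf C}\|_{V^1\to H}\le C\big(\|\mathsf C\|_\infty+\sigma^{-1/2}\|\nabla\mathsf C\|_\infty\big).
\end{equation}
Products and commutators of two such operators thus map $V$ to $V'$. For $U\in\mathcal D$ we have $L_U=N_{\mathsf C}$ with $\mathsf Cv=-U\otimes v-v\otimes U$.

\begin{lemma}\label{two}
Let $\cN_0$ be a perturbation of lower order and $\varphi\in C_c^\infty(0,T)$. Lemma \ref{conv} applies, for large $n$, in the following two cases.
\begin{enumerate}
\item $\cN_n=\cN_0+\varphi N_n$ and $\cN=\cN_0+\varphi N$, where $N_n\to N$ strongly in $L(V,V')$ and $\lim_{\sigma\to\infty}\limsup_n\|N_n\|_\sigma=0$.
\item $N_j=N_{\mathsf C_j}$, $j=1,2$, with $\|\mathsf C_j\|_\infty$ below a constant depending only on $\varphi$, and
\[
\cN_n=\cN_0+\sqrt{2n}\,\varphi\,\big(\sin(nt)N_1+\cos(nt)N_2\big),\qquad \cN=\cN_0+\varphi^2[N_1,N_2].
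\]
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1) take $v_n=v$ and use dominated convergence.

In case (2), tameness follows from \eqref{NC}. With $N_\pm=(N_2\mp iN_1)/\sqrt2$ we have $\cN_n-\cN_0=\sqrt n\sum_\pm e^{\pm int}N_\pm\varphi$. Multiplication by $\varphi$ has norm at most $\int(1+|\tau|)^{1/2}|\hat\varphi|$ on $X^+$. At least one of $|\tau|$ and $|\tau\pm n|$ is $\ge n/2$, so
\[
\|\sqrt n\,e^{\pm int}N_\pm\|_{X^+\to X^-}\le\sqrt2\max\big(\|N_\pm\|_{H\to V^{-1}},\|N_\pm\|_{V^1\to H}\big).
\]
With \eqref{NC} this gives (C1).

For (C2) put
\[
z_\pm=n(D\pm in)^{-1}\varphi N_\pm v,\qquad v_n=v+n^{-1/2}\sum\nolimits_\pm e^{\pm int}z_\pm .
\]
For $|\tau|\le n/2$ the operators $n(i\tau\pm in+\Lambda)^{-1}$ and $(n\Lambda)^{1/2}(i\tau\pm in+\Lambda)^{-1}$ have norm at most $2$ on $H$. They tend strongly to $\mp i$ and to $0$ respectively. For the other $\tau$ their norms are at most $n$, while $\varphi N_\pm v$ is a Schwartz function with values in $H$. Hence $z_\pm\to\mp i\varphi N_\pm v$ in $\cF^0$ and $v_n\to v$ in $\cF^1$. Now
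\begin{align*}
(D-\cN_n)v_n={}&(D-\cN_0)v-\cN_0(v_n-v)-\varphi(N_-z_++N_+z_-)\\
&-\sum\nolimits_\pm e^{\pm2int}\varphi N_\pm z_\pm .
\end{align*}
Here $\varphi(N_-z_++N_+z_-)\to i\varphi^2[N_+,N_-]v=\varphi^2[N_1,N_2]v$ in $\cF^{-1}$. The last sum tends to $0$ in $X^-$, because $\varphi N_\pm z_\pm$ converges in $\cF^{-1}$, and multiplication by $e^{\pm2int}$ from $\cF^{-1}$ to $X^-$ has norm at most $1$ and tends strongly to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{feedback}]
Call an operator $N$ of lower order \emph{reachable} if every element of $\mathcal P$ of the form $\cN_0+\varphi N$, with $\cN_0$ of lower order, is a limit in $\mathcal P$ of perturbations $\cN_0+L_U$, $U\in\mathcal U$. Replacing one term at a time shows that the reachable operators form a linear space. By Lemma \ref{two}(1), limits in the norm of $L(H,V')$ of reachable operators are reachable. Every test function is a difference of two squares of test functions, so it suffices to check the definition for the coefficients $\pm\varphi^2$.

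{\bf Step 1. Every $N_{\mathsf C}$ is reachable.} Take orthogonal unit vectors $\ell,\xi$ and $a\in C_c^\infty(O)$. The field
\[
Z_k=\frac{\xi\,\ell\cdot\nabla-\ell\,\xi\cdot\nabla}{ik^{3/2}}\big(ae^{ik\ell\cdot x}\big)=k^{-1/2}e^{ik\ell\cdot x}(a\xi+k^{-1}a_1)
\]
is divergence free, and $a_1$ does not depend on $k$. By this formula and density, $(I-P)(\omega\xi e^{ik\ell\cdot x})\to0$ in $L^2$ for every $\omega\in L^2(O)$. Hence for $v\in V$
\begin{equation}\label{LZ}
k^{-1/2}L_{Z_k}v=-ia(\ell\cdot v)\xi e^{ik\ell\cdot x}+o(1)\quad\text{in }L^2 .
\end{equation}
Also $|L_{Z_k}v|\le C(k^{1/2}|v|+k^{-1/2}\|v\|)$. Let $U_1,U_2$ be the real and imaginary parts of $Z_k$, so that $\|U_j\|_\infty=O(k^{-1/2})$. Apply the divergence form of $L_{U_j}$ to \eqref{LZ} and use $\cos^2+\sin^2=1$. This gives
\[
[L_{U_1},L_{U_2}]v\to P\dv\big(2a^2(\ell\cdot v)\,\xi\otimes\xi\big)\ \text{ in }V',\qquad
\|[L_{U_1},L_{U_2}]\|_\sigma\le C(\sigma^{-1/2}+k^{-1}).
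\]
Exchanging $U_1$ and $U_2$ changes the sign. By Lemma \ref{two}(1) and then (2), the limit operator is reachable. So is $v\mapsto P\dv(a^2(\ell\cdot v)I)=0$.

It remains to see that the maps $v\mapsto(\ell\cdot v)\xi\otimes\xi$ with $\xi\perp\ell$, together with the maps $v\mapsto(\ell\cdot v)I$, span $L(\R^d,\mathbb S)$. If $m\in L(\mathbb S,\R^d)$ annihilates them under the trace pairing, then $m(\xi\otimes\xi)$ is parallel to $\xi$ for all $\xi$. It therefore equals $(c\cdot\xi)\xi$ for some vector $c$, and $c=m(I)=0$.

{\bf Step 2. Commutators with disjoint supports are reachable.} Let $G$ be the Neumann function of $-\Delta$ in $\Omega$. For a compactly supported field $R$ of symmetric matrices and $x$ outside its support,
\[
(P\dv R)(x)=\int\mathfrak g(x,y)R(y)\,dy,\qquad \mathfrak g(x,y)R=\nabla_x\big(\nabla_y^2G(x,y):R\big).
\]
For $k\in L^2(O\times O;L(\R^d,\mathbb S))$ put $K_kv=P\dv\int k(\cdot,y)v(y)\,dy$. Its norm in $L(H,V')$ is at most $\|k\|_{L^2}$. If $\mathsf C_1,\mathsf C_2$ have disjoint supports, then $[N_{\mathsf C_1},N_{\mathsf C_2}]=K_k$ with
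\begin{equation}\label{ker}
k(x,y)=\mathsf C_1(x)\mathfrak g(x,y)\mathsf C_2(y)-\mathsf C_2(x)\mathfrak g(x,y)\mathsf C_1(y).
\end{equation}
So the commutator is of lower order. Given $\varphi$, write it as a sum of $j^2$ copies of $[N_{\mathsf C_1/j},N_{\mathsf C_2/j}]$ with $j$ large. Apply Lemma \ref{two}(2) to one copy at a time, and then Step 1.

{\bf Step 3. Every $K_k$ is reachable.} The function $G$ differs from the fundamental solution $\mathsf E(x-y)$ by a function smooth in $\Omega\times\Omega$. By homogeneity $z\cdot\nabla\nabla^2\mathsf E(z)=-d\,\nabla^2\mathsf E(z)$, which is an invertible matrix. So $\nabla^3\mathsf E(z):\mathbb S\to\R^d$ is onto. If $O$ is small, it follows that $\mathfrak g(x,y)$ is onto, with norm comparable to $|x-y|^{-d-1}$, for all $x\ne y$ in $O$. Moreover $\dv_x\mathfrak g(x,y)R=0$ for $x\neq y$.

The kernels $k$ with $K_k$ reachable form a closed subspace. Let $m\in L^2(O\times O;L(\mathbb S,\R^d))$ annihilate it under the pairing $\iint\operatorname{tr}(mk)$. Use \eqref{ker} with $\mathsf C_j(x)v=a_j(x)(\eta_j\cdot v)R_j$. For almost all $(x,y)$, all vectors $\eta_j$ and all $R_j\in\mathbb S$, we get
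\[
\big(\eta_2\cdot m(x,y)R_1\big)\big(\eta_1\cdot\mathfrak g(x,y)R_2\big)=\big(\eta_2\cdot\mathfrak g(y,x)R_1\big)\big(\eta_1\cdot m(y,x)R_2\big).
\]
Hence $m(x,y)=\mu(x,y)\mathfrak g(y,x)$, where $\mu$ is a symmetric scalar function, locally square integrable off the diagonal.

For $q\in C_c^\infty(O)$ the kernel $k(x,y)v=(\nabla q(y)\cdot v)R(x)$ has $K_k=0$. Therefore $\dv_y m(x,y)R=0$ for all $R\in\mathbb S$. Off the diagonal this reads $\nabla_y\mu\cdot\mathfrak g(y,x)R=0$ in distributions. As $\mathfrak g$ has a smooth right inverse, $\nabla_y\mu=0$. By symmetry $\nabla_x\mu=0$. The complement of the diagonal in $O\times O$ is connected, so $\mu$ is constant. Since $\mathfrak g\notin L^2$, we conclude that $m=0$.

Finally, if $z'=\Delta\phi$ with $\phi\in\mathcal D$, then $z'=\dv(\nabla\phi+\nabla\phi^{\top})$. So $v\mapsto(v,z)z'$ has the form $K_k$.
\end{proof}

\section{Scalar equations}

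Fix $\chi\in C_c^\infty(-3/4,3/4)$ with $0\le\chi\le1$ and $\chi=1$ near $0$. Fix $\eps_0\in(0,1/100)$ so small that $\chi(\vartheta)(\beta_0+\beta_1\vartheta)$ has second derivative at most $1/2$ in modulus for all $\beta$ in the disc $\mathbb D=\{\beta\in\R^2:|\beta|\le4\eps_0\}$. For $0<w<1/4$ define a nonnegative function on $\T=[-1/2,1/2)$ by
\[
b_\beta(\theta)=\chi(\vartheta)(1+\beta_0+\beta_1\vartheta-\vartheta^2),\qquad \vartheta=\theta/w .
\]
Put $J_\pm=\pm[1/2,3]$.

\begin{definition}
A \emph{step map} is a smooth decreasing diffeomorphism $g$ of $\R$, affine near $\pm\infty$, with a compact interval $E\subset[-\eps_0,\eps_0]$ such that
\[
|g'|\ge9\ \text{ on }E,\qquad |g'|\le1/9\ \text{ on }J_\pm,\qquad |g\pm1|\le\eps_0\ \text{ on }E_\pm .
\]
Here $E_+$ and $E_-$ are the closures of the right and left components of $[-3,3]\setminus E$.
\end{definition}

\begin{theorem}\label{scalar}
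Let $\alpha$ be Diophantine and $g$ a step map. There are $w,\eta>0$ with the following property. If $Q(\beta,\theta,x)$ is within $\eta$ of $g(x)-b_\beta(\theta)$ in $C^2(\mathbb D\times\T\times\R)$, then there is $\beta\in\mathbb D$ for which the equation
\begin{equation}\label{rec}
x_{k+1}=Q_{\theta+k\alpha}(x_k),\qquad Q_\theta=Q(\beta,\theta,\cdot),
\end{equation}
has these two properties.
\begin{enumerate}
\item For $\theta$ in a dense $G_\delta$ set it has exactly one solution $\Z\to[-3,3]$.
\item For no $\theta$ does it have an almost periodic solution $\Z\to[-3,3]$. More generally, there is no almost periodic sequence of probability measures on $[-3,3]$, in the weak topology, with $\mu_{k+1}=(Q_{\theta+k\alpha})_*\mu_k$.
\end{enumerate}
\end{theorem}

\begin{proof}
Solutions of \eqref{rec} are called \emph{orbits over} $\theta$. Write $\partial=w\partial_\theta$. For small $\eta$ each $Q_\theta$ is a decreasing diffeomorphism which maps $[-3,3]$ into itself, with $|Q_\theta'|\ge8$ on $E$ and $|Q_\theta'|\le1/8$ on $J_\pm$. Let $L\ge1$, independent of $w,\eta,\beta$, bound the first and second derivatives of $Q_\theta$ and $Q_\theta^{-1}$ with respect to $\partial$ and $\partial_x$. Constants $C$ depend only on $L$. We choose, in this order, a large integer $n_0\ge4$ and $K=2n_0$, then small $\eps$ and $\eta$, and finally small $w$. In particular $\eps<1/(20n_0)$ and $(8L)^\eps\le2^{1/10}$.

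{\bf Step 1. Most times are far from the returns to $0$.} Define
\[
m(\theta)=\Big\lceil K\log_2\frac{2w}{\langle\theta\rangle}\Big\rceil\ \text{ if }\langle\theta\rangle<w,\qquad
r_j=\Big\lceil K\log_2\frac{4w}{\langle j\alpha\rangle}\Big\rceil\ \text{ if }0<\langle j\alpha\rangle<2w,
\]
with $m(0)=\infty$, and let both be $0$ otherwise. Then
\begin{equation}\label{maj}
m(\theta+j\alpha)\le r_j\qquad\text{if } j\ne0\text{ and }\langle\theta\rangle\le\langle j\alpha\rangle/2 .
\end{equation}
Call an integer \emph{free} if it lies in no interval $[j-r_j,j+r_j]$ with $r_j>0$. The set of free integers is symmetric.

By \eqref{dio}, the integers $j$ with $\langle j\alpha\rangle<\delta$, including $0$, are at least $(\gamma/2\delta)^{1/\kappa}$ apart. So at most $n(2\delta/\gamma)^{1/\kappa}$ of them lie in $[1,n]$. Summing over $\delta=2^{1-i}w$, $i\ge0$, gives $\sum_{j=1}^nr_j\le\eps n/6$ for all $n$ when $w$ is small. Hence $r_j\le\eps|j|/6$, the integer $0$ is free, and
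\begin{equation}\label{dens}
\#\{j\in[1,n]:j\text{ is not free}\}\le\eps n\qquad(n\ge1).
\end{equation}
Let $I_n=\{\theta:\langle\theta\rangle\le\min(w,\gamma n^{-\kappa}/2)\}$. Then \eqref{maj} applies when $\theta\in I_n$ and $0<|j|\le n$. If $0<\langle\theta\rangle<w$, then $\langle\theta\rangle\le4w2^{-m(\theta)/K}$, and so, for small $w$,
\begin{equation}\label{inI}
\theta\in I_{2m(\theta)}.
\end{equation}

Given $\theta$, call $k$ a \emph{visit} if $m_k=m(\theta+k\alpha)>0$, and call $[k-m_k,k+m_k]$ its \emph{zone}. An integer interval $[a,b]$, $a<b$, is \emph{complete} if it contains the zone of every visit in $[a,b)$. Its \emph{depth} is $\max_{a\le k<b}m_k$. It is \emph{regular} if every orbit with $x_a\in E_\pm$ has $x_b\in J_{\pm(-1)^{b-a}}$. On a regular interval, $|x_b|<1/2$ implies $x_a\in E$, by monotonicity. A step $[k,k+1]$ is regular if $k$ is not a visit, and concatenations of regular intervals are regular. So the following statement holds for $m=0$ and all $\beta$:
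\begin{enumerate}
\item[$(A_m)$] For every $\theta$, every complete interval of depth at most $m$ is regular.
\end{enumerate}

{\bf Step 2. Estimates near $\theta=0$.} Let $n\ge n_0$ be free, assume $(A_{\lfloor\eps n\rfloor})$, and let $\theta\in I_n$. By \eqref{maj}, any subinterval of $[-n,0]$ or $[1,n]$ with free ends is complete of depth at most $\eps n$, hence regular. The step $[n,n+1]$ is regular too.

We treat the past and the future together, in the form $\xi_{k-1}=h_k(\xi_k)$, $1\le k\le n$. In the past, $\xi_k=x_{-k}$, $h_k=Q_{\theta-k\alpha}$ and $x_{-n}\in J_\pm$. In the future, $\xi_k=x_{k+1}$, $h_k=Q_{\theta+k\alpha}^{-1}$ and $x_n\in E$. At free times the orbit lies in $J_+\cup J_-$ in the first case and in $E$ in the second. So $|h_k'(\xi_k)|\le1/8$ for free $k$, and \eqref{dens} gives
\begin{equation}\label{prod}
\prod_{l=i+1}^k|h_l'(\xi_l)|\le8^{i-k}2^{k/10}\qquad(0\le i\le k\le n).
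\end{equation}
If only $x_{-n}\in E_\pm$ is assumed, one factor changes. By the mean value theorem, two orbits over $\theta$ satisfy
\begin{equation}\label{close}
|x_1-\tilde x_1|\le C7^{-n}
\end{equation}
if they lie in the same $E_\pm$ at time $-n$, or if both lie in $E$ at time $n$.

Let $x$ and $y$ be the orbits over $\theta$ with $x_{-n}=(-1)^{n+1}$ and $y_{n+1}=0$. Put
\[
\Delta_n(\theta)=x_1-y_1,\qquad D_n(\beta)=\big(\Delta_n(0),\partial\Delta_n(0)\big).
\]
These are defined and continuous for all $\beta$, whether or not $(A_{\lfloor\eps n\rfloor})$ holds. Under our assumption $x_0\in J_-$ and $y_1\in E$. There is no visit with $0<|k|<1/\eps$, so
\[
|\partial h_k|+|\partial^2h_k|\le s2^{k/10},\qquad s=C\big(\eta+2^{-1/(10\eps)}\big),
\]
and $s$ is as small as we wish. Differentiating the recursion with $\xi_n$ fixed and using \eqref{prod} gives $|\partial\xi_i|\le2s2^{i/5}$. Differentiating again,
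\[
|\partial^2\xi_{k-1}-h_k'\,\partial^2\xi_k|\le Cs2^{2k/5},
\]
so $|\partial^2\xi_0|\le Cs$ by \eqref{prod}. Thus on $I_n$
\begin{equation}\label{shape}
\Delta_n=1-b_\beta+R_n,\qquad |R_n|\le2\eps_0+\eta,\qquad|\partial R_n|+|\partial^2R_n|\le Cs\le\eps_0/2 .
\end{equation}
The function $1-b_0=1-\chi+\chi\vartheta^2$ is at least $\vartheta^2$ for $|\vartheta|\le1$ and equals $\vartheta^2$ near $0$. Also $|\partial^2(\Delta_n-1+b_0)|\le1$. Taylor's formula gives
\begin{equation}\label{parab}
\Delta_n(\theta)\ge\vartheta^2/2-2|D_n|\qquad(\theta\in I_n).
\end{equation}

Now let $n<n'\le2n$ be free and assume $(A_{\lfloor\eps n'\rfloor})$. On $I_{2n}$ the difference $\Delta_{n'}-\Delta_n$ is $O(7^{-n})$ by \eqref{close}, and its second $\partial$-derivative is at most $1$ by \eqref{shape}. For small $w$, $I_{2n}$ contains $\{|\vartheta|\le7^{-n/2}\}$ for all $n$. By Taylor's formula and the choice of $n_0$,
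\begin{equation}\label{incr}
|D_{n'}-D_n|\le C7^{-n/2}\le2^{-n}.
\end{equation}

{\bf Step 3. For a suitable $\beta$, $(A_m)$ holds for all $m$.} Let $n_0<n_1<\cdots$ be the free integers from $n_0$ on. By \eqref{dens}, $n_{i+1}\le2n_i$. Let $\pi_i$ be the radial retraction of $\R^2$ onto the disc of radius $2^{-n_i}$. As $\eps n_0<1$, \eqref{shape} holds for $n_0$ and all $\beta$, and gives $|\beta+D_{n_0}(\beta)|\le3\eps_0$. We may assume $2^{1-n_0}\le\eps_0$. By Brouwer's theorem there is $\beta\in\mathbb D$ with
\begin{equation}\label{brouwer}
D_{n_0}(\beta)+\sum_{i\ge0}\pi_i\big(D_{n_{i+1}}(\beta)-D_{n_i}(\beta)\big)=0 .
\end{equation}
Fix this $\beta$. A positive depth exceeds $K$, so $(A_K)$ holds. Let $m>K$ and assume $(A_{m-1})$. By \eqref{incr}, $\pi_i$ does not change its argument in \eqref{brouwer} when $n_{i+1}\le m$. Therefore
\begin{equation}\label{tuned}
|D_n|\le2^{1-n}\qquad\text{for all free }n\in[n_0,m].
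\end{equation}

We prove $(A_m)$ by induction on the length of a complete interval $[a,b]$ of depth $m$. After a shift of time, $m(\theta)=m$ and $[-m,m]\subset[a,b]$. Choose a free $n\in[m/2,m-1]$. Both $[a,-n]$ and $[n+1,b]$ are complete, unless the latter is a point. Indeed, the zone of a visit $j$ with $0<|j|\le2m$ avoids $\pm n$, by \eqref{maj} and \eqref{inI}. The zone of a visit $j\in[a,b)$ with $|j|>2m$ misses $[-m,m]$. So it remains to show that $[-n,n+1]$ is regular.

Let $x_{-n}\in E_\pm$. Since $[-n,0]$ is regular, $x_0\in J_{\pm(-1)^n}$. If $x_0\in J_+$, then $x_1\in J_-$ because $b_\beta\ge0$, and the regularity of $[1,n+1]$ gives the claim. Suppose that $x_0\in J_-$. The definition of $m(\theta)$ gives $\vartheta^2/2\ge2^{-2m/K}\ge2^{-n/2}$. By \eqref{close}, \eqref{parab} and \eqref{tuned}, every orbit $\tilde x$ over $\theta$ with $\tilde x_n\in E$ satisfies
\[
x_1-\tilde x_1\ge2^{-n/2}-2^{2-n}-C7^{-n}>0,
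\]
as $n_0$ is large. By monotonicity $x_n\in E_{(-1)^{n-1}}$, and so $x_{n+1}\in J_{(-1)^n}$, as required.

{\bf Step 4. Uniqueness holds asymptotically along a sequence.} By \eqref{tuned}, $\Delta_n(0)\to0$ along the free integers. A limit of the orbits defining $\Delta_n(0)$ is an orbit $z:\Z\to[-3,3]$ over $0$ with
\begin{equation}\label{crit}
z_j\in J_{(-1)^{j+1}}\ \text{ for free }j\le0,\qquad z_j\in E\ \text{ for free }j\ge1 .
\end{equation}
Let $\mathcal A(\theta)=[a^-(\theta),a^+(\theta)]$ be the set of values $x_0$ of orbits $\Z\to[-3,3]$ over $\theta$. It is the decreasing intersection of the intervals $Q_{\theta-\alpha}\circ\cdots\circ Q_{\theta-n\alpha}([-3,3])$. So $a^+$ and $-a^-$ are upper semicontinuous, and $Q_\theta(a^\pm(\theta))=a^\mp(\theta+\alpha)$. The orbit over $0$ with value $a^+(\alpha)$ at time $1$ lies in the same $J_\pm$ as $z$ at all free negative times. By \eqref{close} it is $z$. Thus $z_1=a^+(\alpha)$, and $z_j=a^-(j\alpha)$ for even $j$.

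Consecutive denominators of the convergents of $\alpha$ are coprime. So there are infinitely many odd $k>0$ with $\langle k\alpha\rangle<1/k$. We claim that along these $k$
\begin{equation}\label{pinch}
a^\pm((k+1)\alpha)\to z_1 .
\end{equation}
Fix a free $j\ge1$. For large $k$ and any free $b>k+j$, the interval $[k+j,b]$ is complete for $\theta=0$. To see this, let $k+l$ be a visit in $[k+j,b)$. Its zone avoids $b$. If $l\le(\gamma k/2)^{1/\kappa}$, then \eqref{maj} with $\theta=k\alpha$ gives $m((k+l)\alpha)\le r_l<l-j$. Otherwise \eqref{dio} gives $m((k+l)\alpha)=O(\log l)$, which is below $l-j$ for large $k$.

It follows that $z_{k+j}\in E$ for large $k$. So every limit point of the shifted orbits $(z_{k+j})_j$ is an orbit over $0$ that lies in $E$ at all free positive times. By \eqref{close} it is $z$. Hence $a^-((k+1)\alpha)=z_{k+1}\to z_1$. Semicontinuity gives $\limsup a^+((k+1)\alpha)\le a^+(\alpha)=z_1$, and \eqref{pinch} follows.

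{\bf Step 5. Both assertions hold.} For $\delta>0$ the set $\{a^+-a^-<\delta\}$ is open. By \eqref{pinch} it contains $(k+j)\alpha$ for each fixed $j\ge1$ and all large $k$ as above. Hence it is dense, and Baire's theorem gives (1).

Suppose that $(\mu_j)$ is as in (2). Taking a limit of translates, we may assume $\theta=0$. Each $\mu_j$ is supported in $\mathcal A(j\alpha)$. By \eqref{pinch}, $\mu_{k+j}\to\delta_{z_j}$ for every $j\in\Z$. So $z$ is almost periodic. But by \eqref{dens} and \eqref{crit}, the mean of $|z_j|$ is at least $(1-\eps)/2$ over the negative integers and at most $\eps_0+3\eps$ over the positive ones. This is a contradiction.
\end{proof}

\section{Navier--Stokes equations}

Let $O$ be a ball as in Theorem \ref{feedback}. We first construct two forces on short time intervals. The first amplifies one direction, and the second reverses its sign.

\begin{lemma}\label{blocks}
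There are $T_1>0$ and smooth forces $f^a$, $f^b$, $f^c$, compactly supported in $(0,1)\times O$ for the first and in $(0,T_1)\times O$ for the other two, with the following properties. Let $\Phi$ be the time $1$ map of \eqref{NS} with force $f^a$, and $\Psi(\cdot,\eps)$ the time $T_1$ map with force $f^b+\eps f^c$.
\begin{enumerate}
\item $\Phi(0)=0$. For some $r'>0$ all iterates of $\Phi$ are defined on $\BB_{r'}$ and map it into $\BB_{r_0}$.
\item There are $\rho>1$, $e\in V$ and $e^*\in V'$ with $e^*(e)=1$ and $\rho^{-n}D\Phi(0)^n\to e^*(\cdot)e$ in $L(V)$. The functional $e^*$ is continuous on $H$.
\item $\Psi(0,0)=0$. The derivatives $M=D_u\Psi(0,0)$ and $q=\partial_\eps\Psi(0,0)$ satisfy $e^*(M\Pi e)<0$ and $e^*(q)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Step 1. There is $\psi\in\mathcal Z$ with $|\psi|=1$, $\Pi\psi\ne0$ and $B(\psi,\psi)\ne0$.} Both maps are polynomial, so it suffices to show that neither vanishes on all of $\mathcal Z$. If a first eigenfunction $e_1$ were orthogonal to $\mathcal Z$, it would be orthogonal to $\mathcal D$. Then $\operatorname{curl}e_1$ would vanish in $O$. It solves the Helmholtz equation, so it would vanish in $\Omega$, forcing $e_1=0$. If $B(\psi,\psi)=0$ on $\mathcal Z$, then $L_Uv=0$ for all $U,v\in\mathcal Z$. This contradicts \eqref{LZ}, which also holds with $-k^{-2}\Delta Z_k$ in place of $Z_k$.

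{\bf Step 2. Construction of $\Psi$.} Take a unit vector $\psi'\in\mathcal Z$ orthogonal to $\psi$, and put $Kv=(v,\psi)\psi'-(v,\psi')\psi$. Let $\cN=T_1^{-1}\varphi(t/T_1)K$, where $\varphi\in C_c^\infty(0,1)$ has integral $\pi$. By the Dyson series, $M_\cN\to e^{\pi K}$ strongly in $H$ as $T_1\to0$. Moreover $(e^{\pi K}\Pi\psi,\psi)=-|\Pi\psi|^2$. Fix $T_1$ small. Theorem \ref{feedback} with $r=0$ gives $f^b=f_U$ with $(M\Pi\psi,\psi)<0$.

Let $f^c=\varphi_1(t)\psi$, where $\varphi_1\ge0$ is a nonzero test function supported after the support of $U$. Then $q=\int\varphi_1(t)e^{-(T_1-t)A}\psi\,dt$ satisfies $(q,\psi)>0$.

{\bf Step 3. Construction of $\Phi$.} Put $z=A\psi\in\mathcal Z$ and consider
\begin{equation}\label{model}
v'+\mathcal L_\mu v+B(v,v)=0,\qquad \mathcal L_\mu v=Av-\mu(v,z)z .
\end{equation}
At $\mu_0=\|\psi\|^{-2}$ the self-adjoint operator $\mathcal L_{\mu_0}$ is nonnegative with kernel $\R\psi$, by the Cauchy--Schwarz inequality in $V$. For $\mu$ slightly larger it has one simple negative eigenvalue, and the rest of its spectrum is positive.

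Allow $\mu$ to depend on time. By the implicit function theorem, the time $1$ map of \eqref{model} is smooth in $(v(0),\mu)\in V\times L^2(0,1)$ near $(0,\mu_0)$. Fix $r\in(0,r_0]$ so small that it is Lipschitz for $v(0)\in\BB_r$ and $\mu$ near $\mu_0$. Let $\Phi_0$ be the map for $\mu=\mu_0$. The energy and enstrophy estimates give $|\Phi_0v|\le|v|$ and $\|\Phi_0v\|\le C|v|$ on $\BB_r$, and show that $\Phi_0$ is continuous there in the topology of $H$. So for small $r'$ all its iterates map $\BB_{r'}$ into $\BB_{r/2}$, which is compact in $H$.

A solution starting from an $\omega$-limit point of such an orbit has constant energy. It therefore equals $s\psi$ with $s$ constant, and $s^2B(\psi,\psi)=0$ gives $s=0$. By Dini's theorem $\Phi_0^j\to0$ uniformly on $\BB_{r'}$, first in $H$ and then in $V$. Choose $j$ with $\Phi_0^j(\BB_{r'})\subset\BB_{r'/2}$. If a map is uniformly close enough to $\Phi_0$ on $\BB_r$, its first $j$ iterates send $\BB_{r'}$ into $\BB_r$ and its $j$th iterate sends it into itself. Then all its iterates send $\BB_{r'}$ into $\BB_r$.

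Now take a constant $\mu>\mu_0$ close to $\mu_0$. Approximate it in $L^2(0,1)$ by a test function, and apply Theorem \ref{feedback} to get $f^a=f_U$. If both approximations are fine enough, (1) holds and $D\Phi(0)$ is close in norm to $e^{-\mathcal L_\mu}$. So it has a simple real eigenvalue $\rho>1$, and the rest of its spectrum lies in the unit disc. The eigenvectors $e$ and $e^*$ are close to $\psi$ and $(\cdot,\psi)$. This gives (3), after rescaling $f^c$. Since $U=0$ near $t=0$, $D\Phi(0)$ extends to a bounded map $H\to V$. Hence $e^*=\rho^{-1}e^*\circ D\Phi(0)$ is continuous on $H$.
\end{proof}

Given $c>0$, $b\in\R$ and a large integer $n$, define $t_n$ by $\rho^{2n}e^{-\lambda_1t_n}=c$. A \emph{stage} consists of the following forces in succession: $n$ copies of $f^a$; no force for a time $t_n$; the force $f^b+\rho^{-2n}bf^c$; and $n$ more copies of $f^a$. In the variable $v=\rho^nu$ it acts by
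\[
F_n(v,b)=\rho^n\Phi^n\Big(\Psi\big(S(t_n)\Phi^n(\rho^{-n}v),\rho^{-2n}b\big)\Big).
\]

\begin{lemma}\label{stage}
There is a bounded real analytic function $h:\R\to\R$ with $h'(0)<0$ such that, for every $c>0$,
\[
F_n(v,b)\to\big(c\,h(e^*(v))+b\big)e .
\]
On each bounded subset of $V\times\R$, $F_n$ is defined for large $n$, and the convergence is uniform together with each derivative.
\end{lemma}

\begin{proof}
We use Poincar\'e's parametrization of an unstable curve. Put $\Gamma_n(v)=\Phi^n(\rho^{-n}v)$. Choose an equivalent norm on the complexification of $V$ in which $D\Phi(0)$ has norm $\rho$. The numbers $a_j=\rho^{n-j}\|\Phi^j(\rho^{-n}v)\|$ satisfy $a_{j+1}\le a_j+C\rho^{j-n}a_j^2$ for $j<n$. So the $\Gamma_n$ are holomorphic and uniformly bounded on a fixed complex ball. By Cauchy's estimates they are uniformly Lipschitz on a smaller ball, and
\begin{equation}\label{lin}
\rho^n\Gamma_k(\rho^{-n}v)=\rho^{-k}D\Phi(0)^kv+O(\rho^{-n})
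\end{equation}
uniformly in $k$ and in bounded $v$. Now $\Gamma_{n+k}(v)=\Gamma_n(\rho^n\Gamma_k(\rho^{-n}v))$. This shows first that $\Gamma_n(se)$ converges uniformly for small $s$ to a holomorphic curve $\Gamma(s)=se+O(s^2)$. It then shows that $\Gamma_n(v)\to\Gamma(e^*(v))$ uniformly near $0$.

By Lemma \ref{blocks}(1), the relation $\Gamma(\rho s)=\Phi(\Gamma(s))$ extends $\Gamma$ to an analytic curve $\R\to\BB_{r_0}$. The identity $\Gamma_n(v)=\Phi^k(\Gamma_{n-k}(\rho^{-k}v))$, with $k$ fixed, extends the convergence, with derivatives, to every bounded real set.

For the other parts of the stage, Lemma \ref{decay}, Taylor's formula and \eqref{lin} give
\[
\rho^{2n}S(t_n)\to cW,\qquad \rho^{2n}\Psi(\rho^{-2n}u,\rho^{-2n}b)\to Mu+bq,\qquad \rho^n\Phi^n(\rho^{-2n}u)\to e^*(u)e .
\]
The first limit is uniform on the complex ball of radius $2r_0$, and the others on complex bounded sets, so derivatives converge too. The lemma follows with $h(s)=e^*(MW(\Gamma(s)))$, for which $h'(0)=e^*(M\Pi e)$.
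\end{proof}

\begin{theorem}\label{main}
Let $\Omega\subset\R^d$, $d=2,3$, be a bounded connected domain with smooth boundary, $O\subset\Omega$ a nonempty open set, $\nu>0$ and $\alpha$ Diophantine. There are $T>0$ and $\mathbf F\in C_c^\infty(\T^2\times O;\R^d)$ such that \eqref{NS} with the quasi-periodic forces
\[
f_\theta(t,x)=\mathbf F(t/T,\ \theta+\alpha t/T,\ x),\qquad\theta\in\T,
\]
has the following properties.
\begin{enumerate}
\item For no $\theta$ is there an almost periodic Leray--Hopf solution. More precisely, there is $\psi_*\in H$ such that $(u(t),\psi_*)$ is not asymptotically almost periodic, for any $\theta$ and any Leray--Hopf solution $u$ on a half-line $[t_0,\infty)$.
\item For $\theta$ in a dense $G_\delta$ set there is exactly one bounded Leray--Hopf solution on $\R$. It is strong, comparable with $f_\theta$, and almost automorphic in $V$.
\end{enumerate}
\end{theorem}

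\begin{proof}
We may assume that $\nu=1$ and that $O$ is a small ball.

{\bf Step 1. Finitely many stages produce a step map.} Since $h$ is bounded, $h'$ exceeds $h'(0)$ somewhere on each side of $0$. So $h'$ has a negative local minimum at some $s_0$. By analyticity there are $a>0$ and an integer $p\ge1$ such that, as $\delta\to0$,
\[
h_\delta(x):=\frac{h(s_0+\delta x)-h(s_0)}{\delta|h'(s_0)|}=-x+a\delta^{2p}x^{2p+1}+O(\delta^{2p+1})\quad\text{in }C^1[-3,3].
\]
Put $g_1=(1+a\delta^{2p})h_\delta$. For small $\delta$ it maps $[-3,3]$ into itself with negative derivative, and
\[
g_1\circ g_1(x)=x+2a\delta^{2p}\big(x-x^{2p+1}+O(\delta)\big)\quad\text{in }C^1[-3,3].
\]
Fix $\delta$ so small that $g_1\circ g_1$ has exactly three fixed points there, all hyperbolic: the source $0$, and two sinks within $\eps_0/2$ of $\pm1$. Choose $c_0>0$ with $c_0h_\delta(\R)\subset[-3,3]$. Let $\bar g$ be $c_0h_\delta$ followed by $2N$ iterates of $g_1$, and let
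\[
E=\{x\in[-3,3]:|\bar g(x)|\le1-\eps_0\}.
\]
For large $N$ we have $|\bar g|\le1+\eps_0$ on $\R$. As $N\to\infty$, $\bar g'\to0$ uniformly on $J_\pm$, and the inverse of the $2N$th iterate of $g_1$ tends to $0$ in $C^1[-1+\eps_0,1-\eps_0]$. Hence $E$ shrinks to $0$ and $\min_E|\bar g'|\to\infty$. Fix $N$ so large that $\bar g|_{[-3,3]}$ extends to a step map $g$. Let $w$ and $\eta$ be given by Theorem \ref{scalar}.

Use the coordinates $v=(s_0+\delta x)e+y$ with $y\in\ker e^*$. By Lemma \ref{stage}, every map $(x,y)\mapsto(ch_\delta(x)+b,0)$ with $c>0$ is a limit of stages. Composing $2N+1$ stages, we obtain maps
\begin{equation}\label{period}
\mathcal M_n(\beta,\theta,x,y)\to\big(\bar g(x)-b_\beta(\theta),\,0\big)
\end{equation}
in $C^3$ on bounded sets, as $n\to\infty$. Let $T=T(n)$ be their duration. The corresponding force has the form $f^0+b_\beta(\theta)f^1$ with $f^0,f^1\in C_c^\infty((0,T)\times O)$. Define
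\[
\mathbf F(\phi_1,\phi_2,x)=f^0(T\phi_1,x)+b_\beta(\phi_2-\alpha\phi_1)f^1(T\phi_1,x),\qquad0\le\phi_1<1 .
\]
This is smooth on $\T^2\times O$. For the force $f_\theta$, the map from time $kT$ to time $(k+1)T$ is $\mathcal M_n(\beta,\theta+k\alpha,\cdot)$. It remains to choose $n$ and $\beta$.

{\bf Step 2. Every Leray--Hopf solution is captured.} The quantity $\sup_t|f_\theta(t)|$ is bounded independently of $n,\beta,\theta$. By \eqref{absorb} there is $R_0$, also independent of them, such that $|u(t)|\le R_0$ for all large $t$. If $u$ is bounded on $\R$, this holds for all $t$.

Consider the unforced interval, of length $t_n$, in the last stage of a period on which $|u|\le R_0$. By the energy inequality, within time $R_0^2/r_0^2$ of its start there is an admissible $s$ with $u(s)\in\BB_{r_0}$. By Proposition \ref{classical}(2) and Lemma \ref{decay}, at its end $\|u\|\le Ce^{-\lambda_1t_n}\le C'\rho^{-2n}$. By the last two limits in the proof of Lemma \ref{stage}, $v=\rho^nu$ lies at the end of the period in a ball $\BB_{R_1}$ independent of $n$.

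Enlarge $R_1$ so that this ball contains the box $\mathcal K=\{|x|\le3,\ \|y\|\le1\}$. By \eqref{period}, for large $n$ the map $\mathcal M_n$ is defined on $\BB_{R_1}$ and sends it into $\mathcal K$. So $u$ remains strong, and from the next period on $v_k=\rho^nu(kT)$ is an orbit of $\mathcal M_n$ in $\mathcal K$. In particular, bounded Leray--Hopf solutions on $\R$ are strong, and they correspond bijectively to orbits $\Z\to\mathcal K$.

{\bf Step 3. The dynamics in $\mathcal K$ is scalar.} Multiply the difference of the two sides of \eqref{period} by a fixed cutoff in $x$ equal to $1$ on $[-3,3]$, and call the result $(\mathfrak r_1,\mathfrak r_2)$. Its $C^3$ norm $\delta_n$ on $\{\|y\|\le1\}$ tends to $0$. The map
\[
(x,y)\mapsto(x',y')=\big(g(x)-b_\beta(\theta)+\mathfrak r_1,\ \mathfrak r_2\big)
\]
agrees with $\mathcal M_n$ on $\mathcal K$.

We apply the graph transform to maps $Y:\mathbb D\times\T\times\R\to\ker e^*$ with $\|Y\|_{C^3}\le1$. For large $n$, on the graph of $Y$ the map $x\mapsto x'$ is a diffeomorphism of $\R$. The derivatives of its inverse of orders $1$ to $3$ are bounded independently of $Y$ and $n$. So the image of the graph, taken over $\theta+\alpha$, is the graph of a map $\mathcal TY$ with $\|\mathcal TY\|_{C^3}\le C\delta_n\le1$. Comparing the images of $(x,y)$ and $(x,Y(\beta,\theta,x))$ gives
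\begin{equation}\label{attr}
\|y'-\mathcal TY(\beta,\theta+\alpha,x')\|\le C\delta_n\|y-Y(\beta,\theta,x)\|.
\end{equation}
Thus $\mathcal T$ is a contraction in the uniform norm. By interpolation its iterates converge in $C^2$ to an invariant graph $Y$. The map $Q=g-b_\beta+\mathfrak r_1(\cdot,Y)$ induced on it is within $C\delta_n$ of $g-b_\beta$ in $C^2$. Fix $n$ large with $C\delta_n\le\eta$, and take $\beta$ from Theorem \ref{scalar}.

By \eqref{attr}, the orbits $\Z\to\mathcal K$ lie on the graph, and so correspond bijectively to the solutions $\Z\to[-3,3]$ of \eqref{rec}. Forward orbits in $\mathcal K$ satisfy
\begin{equation}\label{asym}
x_{k+1}=Q_{\theta+k\alpha}(x_k)+o(1)\qquad(k\to+\infty).
\end{equation}

{\bf Step 4. No solution is asymptotically almost periodic.} Write $e^*=(\cdot,\psi_*)$ with $\psi_*\in H$. Suppose that $(u(t),\psi_*)$ is asymptotically almost periodic. Then $x_k=\tilde x_k+o(1)$ for an almost periodic sequence $\tilde x$, necessarily with values in $[-3,3]$. The sequence $\tilde x_{k+1}-Q_{\theta+k\alpha}(\tilde x_k)$ is almost periodic, and tends to $0$ by \eqref{asym}. So it vanishes, contradicting Theorem \ref{scalar}(2).

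{\bf Step 5. The unique bounded solution is comparable with the force.} Let $\theta$ be as in Theorem \ref{scalar}(1). By Steps 2 and 3 there is exactly one bounded solution $u$ on $\R$. The points $u(kT)$ lie in a compact subset of $V$, given by the graph of $Y$ over $\T\times[-3,3]$. By Proposition \ref{classical}(1), the translates of $u$ have compact closure in $C(\R,V)$. Their limits are bounded strong solutions for the corresponding limit forces.

If $f_\theta^{t_j}\to f_\theta$, every limit point of $u^{t_j}$ is therefore equal to $u$. This is comparability. Finally, any sequence has a subsequence $(t_j)$ along which $f_\theta^{t_j}\to\tilde f$ uniformly on $\R$ and $u^{t_j}\to\tilde u$. Then $\tilde f^{-t_j}\to f_\theta$, and the same reasoning gives $\tilde u^{-t_j}\to u$. So $u$ is almost automorphic.
\end{proof}

\begin{coro}
For the forces of Theorem \ref{main}, no Leray--Hopf solution on $\R$ is weakly almost periodic in $H$, or strongly comparable with the force.
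\end{coro}

\begin{proof}
In either case $(u(t),\psi_*)$ would be almost periodic.
\end{proof}

\begin{remark}
The proof gives no explicit value for $T$ or for the size of $\mathbf F$. It makes no claim about Liouville ratios $\alpha$, or about almost periodicity in the mean (Besicovitch) sense.
\end{remark}

\section{Applications}

We give two examples, both based on the forces of Theorem \ref{main}.

\begin{example}
Let $\Omega$ be the unit disc or ball, and $\alpha=(\sqrt5-1)/2$. Consider the forces
\[
\lambda\,\mathbf F(t/T,\ \theta+\alpha't/T,\ x).
\]
If $\alpha'$ is rational, the force is periodic, and there is a periodic weak solution for every $\lambda$ \cite{Yu,Pd,P1}. If $\lambda$ is small, there is an almost periodic solution for every $\alpha'$ \cite{Fo,P2}. For $\lambda=1$ and $\alpha'=\alpha$ there is none. So the periodic theorem does not extend to two frequencies, and smallness cannot be dropped from the almost periodic theorem.
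\end{example}

\begin{example}
The solutions in \cite{CL,LL} are recurrent in distribution. Passing to distributions does not help here. Let $u(t)$, $t\in\R$, be a measurable random process with $\sup_t\mathbb E|u(t)|^2<\infty$, almost all of whose paths are Leray--Hopf solutions for $f_\theta$. Almost surely $\int_{-\infty}^0e^{\lambda_1s}|u(s)|^2ds<\infty$, so by \eqref{absorb} almost all paths are bounded. By Steps 2 and 3 in the proof of Theorem \ref{main}, the laws $\mu_k$ of the coordinates $x_k$ are supported in $[-3,3]$ and satisfy $\mu_{k+1}=(Q_{\theta+k\alpha})_*\mu_k$. By Theorem \ref{scalar}(2), $(\mu_k)$ is not almost periodic. Since $x_k$ is a fixed continuous affine function of $u(kT)\in H$, the law of $u(t)$ is not almost periodic for the weak topology of measures on $H$.
\end{example}

\end{document}
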